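\documentclass[12pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\newcommand{\IC}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\ka}{\mathcal A}
\newcommand{\kh}{\mathcal H}
\newcommand{\kk}{\mathcal K}
\newcommand{\kl}{\mathcal L}
\newcommand{\ko}{\mathcal O}
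\newcommand{\kp}{\mathcal P}
\newcommand{\ks}{\mathcal S}
\newcommand{\ku}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\textbf{\Large Postnikov-Stability for Bridgeland Semistable Complexes}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}{\small\scshape Abstract}
Every complex projective variety carries the Bridgeland stability conditions
constructed by Chunyi Li. We prove that semistability for each of them is a
case of Postnikov-stability. The proof extends Faltings' orthogonality
criterion to these complexes, in every dimension. For arbitrary Bridgeland
stability conditions that criterion is false.
\end{quote}

\subsection*{Introduction}

Hein and Ploog \cite{HP1} introduced P-stability as a way of selecting objects
of a derived category through their morphisms with finitely many fixed objects.
Their comparison theorem says that the $\mu$-semistable vector bundles with
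given Hilbert polynomial on a surface can be selected in this way. In
\cite{HP2} they extended it to $\mu$-semistable and Gieseker semistable sheaves
in any dimension. These results concern sheaves and their Fourier-Mukai images,
and both papers regard a relation with Bridgeland's stability conditions
\cite{Br} as improbable.

We prove the comparison theorem for Bridgeland semistable complexes. Let
$X\subset\IP^n$ be any complex projective scheme and let $\sigma_z$ be one of
the stability conditions of \cite{Li,LLL}, where $z$ lies in the upper half
plane. Then the $\sigma_z$-semistable objects with given phase and Hilbert
polynomial are exactly the P-stable objects for a datum of $2n+2$ perfect
complexes (Theorem \ref{comparison}).

The main work is to construct Fourier-Mukai functors to an elliptic curve which
turn Bridgeland semistability into slope semistability (Theorem
\ref{reduction}). They play the part that the functor to Kronecker modules of
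\'Alvarez-C\'onsul and King \cite{ACK} plays for sheaves. For $z\in\IQ(i)$ they
show that semistability is equivalent to the existence of a suitable orthogonal
object (Theorem \ref{faltings}), as Faltings \cite{Fa} proved on curves. Such
objects were available for stability conditions given by quivers \cite{SV}, and
Tajakka \cite{Ta} carried Faltings' method to the vertical wall of a surface.
The difficulty of going further is pointed out in \cite{AH}. The projectivity
of the moduli spaces for $\sigma_z$ is known \cite{MY}; it is proved there by
wall-crossing, and we do not use it.

Theorem \ref{faltings} does not extend to all stability conditions, and not
even to the connected component of the $\sigma_z$ (Section \ref{example}). We
leave open whether Theorem \ref{comparison} does. The tools for Theorem
\ref{reduction} are developed in Sections \ref{products}--\ref{injective},
which are independent of Sections \ref{orthogonal}--\ref{example}.

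On notation: the ground field is $\IC$, functors are derived, and
$\hom^j(A,B)$ is the dimension of $\Hom^j(A,B)=\Hom(A,B[j])$. The Hilbert
polynomial of a complex $A$ is $l\mapsto\chi(A(l))$. The upper half plane is
$\IH$.

\subsection*{P-stability}

A \emph{P-datum} consists of finitely many objects $C_i$ and nonnegative
integers $N^j_i$, almost all zero.

\begin{definition}
An object $A$ is \emph{P-stable} for $(C_\bullet,N)$ if
$\hom^j(C_i,A)=N_i^j$ for all $i,j$, and if the $C_i$ with $i\ge0$ can be made
into a complex having a convolution $K$ with $\Hom^*(A,K)=0$.
\end{definition}

This is the convention of \cite{HP2}. On a smooth variety, Serre duality turns
the numerical conditions into those of \cite{HP1}. Our data will be
\emph{passive}: $C_i=0$ for $i\ge0$, so that the condition on $K$ is empty.

\subsection*{Bridgeland stability}

A stability condition $(Z,\kp)$ is always assumed to have the support property.
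We write $\kp(I)$ for the category of objects whose \emph{phases}, that is, the
phases of their Harder-Narasimhan (HN) factors, lie in the interval $I$. For
$\theta\in\IR$ put
\[ \ell_\theta(A):=\operatorname{Im}\bigl(e^{-i\pi\theta}Z(A)\bigr),\qquad
   h_\theta(A):=\ell_\theta(\kh^0A), \]
where $\kh^j$ is cohomology for the heart $\kp(\theta,\theta+1]$. On this heart
$\ell_\theta$ is nonnegative and vanishes exactly on $\kp(\theta+1)$. So
$h_\theta(A)=0$ if and only if $A$ has no phase in $(\theta,\theta+1)$. We call
$\theta$ \emph{Gaussian} if $e^{i\pi\theta}\in\IR\cdot\IQ(i)$. Such $\theta$
are dense.

We use the following known results.

\begin{itemize}
\item[(S1)] Let $Y$ be a product of $d$ elliptic curves, $H$ the sum of the
$d$ fibre classes, and $z\in\IH\cap\IQ(i)$. There is a stability condition
$\sigma_z$ on $Y$, with respect to the lattice $\Lambda=(\IZ^2)^{\otimes d}$ of
ranks and degrees along the factors, such that $Z=\int e^{-zH}\ch$ and points
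have phase $0$ (\cite{Liu}, \cite[Theorem 4.5]{LMP}; we have shifted phases by
one). For every stability condition with respect to $\Lambda$, points are
stable of a common phase \cite{FLZ}. This phase and the central charge
determine the stability condition \cite[Theorem 1.1]{LMP}.

\item[(S2)] Let $f:Y\to Y'$ be a finite morphism of smooth projective
varieties. A stability condition on $Y'$ with
$f_*\ko_Y\otimes\kp(\phi)\subset\kp(\ge\phi)$ for all $\phi$ induces one on
$Y$, with central charge $Z\circ f_*$ and slicing $\{A:f_*A\in\kp(\phi)\}$. If
$f$ is surjective, a stability condition on $Y$ with
$f^*f_*\kp(\phi)\subset\kp(\le\phi)$ for all $\phi$ induces one on $Y'$ along
$f^*$ in the same way (\cite[\S2]{Po}, \cite[\S3]{Li}).

\item[(S3)] Fix an elliptic curve $E$ and let
$g:E^n\to(\IP^1)^n\to\IP^n$ be the quotient by inversions and permutations.
Then $\sigma_z$ induces along $g^*$ a stability condition $\sigma_z$ on
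$\IP^n$. These extend to a continuous family over all $z\in\IH$, and semistable
objects with fixed class and phase form bounded families. For a closed
subscheme $\iota:X\subset\IP^n$ and $\operatorname{Im}z\gg0$, a stability
condition on $X$ is induced along $\iota_*$ (\cite{Li},
\cite[Theorem 1.1 and \S1.6]{LLL}).
\end{itemize}

For $A\in\Db(X)$ and any $z\in\IH$, semistability, phases, $Z(A)$ and
$h_\theta(A)$ refer to $\iota_*A$. With this convention we need no lower bound
on $\operatorname{Im}z$.

\section{Orthogonal objects}\label{orthogonal}

In this section $z\in\IH\cap\IQ(i)$, so that all phases are Gaussian.

\subsection{Reduction to an elliptic curve}

Let $J=\IC/\IZ[i]$. We equip $J$ with slope stability, normalised as in Section
\ref{products} so that its central charge is $(-2-z)^n(\deg-z\rk)$. An exact
functor \emph{respects} an object $A$ if it takes each HN factor of $A$ to a
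semistable object of the same phase.

\begin{theorem}\label{reduction}
For every finite set $\ks$ of objects of $\Db(\IP^n)$ there are a Fourier-Mukai
functor $\Psi:\Db(\IP^n)\to\Db(J)$ and a number $c>0$ such that
\begin{itemize}
\item[(a)] $Z(\Psi A)=c\,Z(A)$ for all $A$,
\item[(b)] $h_\theta(\Psi A)\ge c\,h_\theta(A)$ for all $A$ and all $\theta$,
\item[(c)] $\Psi$ respects every object of $\ks$.
\end{itemize}
\end{theorem}

\begin{proof}
Section \ref{products} provides stability conditions on
$Y_m=(\IP^1)^m\times J$ for $0\le m\le n$. Pull back from $\IP^n$ to
$(\IP^1)^n$ and push forward to a fibre of $Y_n\to J$. By Lemma \ref{box}, this
functor preserves central charges, semistability and phases. Now apply
Proposition \ref{step} for $m=n,\dots,1$, each time to the images of the HN
factors of the members of $\ks$, and compose.
\end{proof}

\subsection{Faltings' criterion for complexes}

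\begin{definition}
A perfect complex $C$ on $X$ is a \emph{test object for $\theta$} if there is
$c>0$ such that $\chi(C,A)=c\,\ell_\theta(A)$ and
$\hom(C,A)\ge c\,h_\theta(A)$ for all $A\in\Db(X)$.
\end{definition}

For slope stability on a curve, every nonzero vector bundle is a test object
for some $\theta$, by Riemann-Roch. Applying the definition to $A[j]$ shows
that a test object satisfies
\begin{equation}\label{detect}
\Hom^j(C,A)=0\ \Longrightarrow\
A\text{ has no phase in }(\theta-j,\theta-j+1).
\end{equation}

For Gaussian $\theta$ there are infinitely many stable objects $F$ of phase
$\theta$ on $J$. By Riemann-Roch, $\chi(F,-)$ is a positive multiple of
$\ell_\theta$. Serre duality shows that different such $F$ are orthogonal, and
that
\begin{equation}\label{curve}
\Hom^j(F,B)=0\quad\text{for } B\in\kp(\theta,\theta+1),\ j\ne0.
\end{equation}
Every object of $\Db(J)$ is the direct sum of its HN factors, so $F$ is a test
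object on $J$. Let $\Psi$ be as in Theorem \ref{reduction}, with left adjoint
$\Psi^L$, and put
\[ C(\Psi,F):=\iota^*\Psi^LF,\qquad\text{so that}\qquad
   \Hom^j(C(\Psi,F),A)=\Hom^j(F,\Psi\iota_*A). \]
By (a) and (b), this is a test object for $\theta$ on $X$.

\begin{theorem}\label{faltings}
For $A\in\Db(X)$ and Gaussian $\theta$, the following are equivalent:
\begin{itemize}
\item[(i)] All phases of $A$ lie in $\theta+\IZ$.
\item[(ii)] There is a test object $C$ for $\theta$ with $\Hom^*(C,A)=0$.
\end{itemize}
In particular, a nonzero object of $\kp(0,1]$ is semistable if and only if it
is orthogonal to a test object.
\end{theorem}

\begin{proof}
That (ii) implies (i) is \eqref{detect}. Given (i), choose $\Psi$ respecting
$\iota_*A$. Then $\Psi\iota_*A$ is an iterated extension of shifts of finitely
many stable objects of phase $\theta$. Take $C=C(\Psi,F)$ with $F$ different
from all of them.
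\end{proof}

\section{The comparison theorem}\label{compare}

Theorem \ref{reduction} treats finitely many objects. The next lemma lets us
pass to bounded families.

\begin{lemma}\label{finite}
Let $z\in\IH\cap\IQ(i)$ and let $\theta_1<\theta_2\le\theta_1+1$ be Gaussian.
For every bounded family $\ku\subset\kp(\theta_1,\theta_2)$ on $\IP^n$ there is
a finite set $\ks$ such that $\Psi(\ku)\subset\kp(\theta_1,\theta_2)$ for every
exact functor $\Psi$ respecting the objects of $\ks$.
\end{lemma}

\begin{proof}
The heart $\ka=\kp(\theta_1,\theta_1+1]$ is noetherian, since $Z$ and
$\ell_{\theta_1}$ have discrete images \cite[Proposition 5.0.1]{AP}. Let $S$ be
smooth projective with $\ko_S(1)$ very ample. By \cite[Theorem 2.6.1]{AP} there
is a t-structure on $\Db(S\times\IP^n)$, local over $S$, whose heart consists
of the objects $B$ with $\pr_*(B\otimes\ko_S(m))\in\ka$ for $m\gg0$. An object
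whose derived fibre at $s\in S$ lies in $\ka$ belongs to the heart over a
neighbourhood of $s$ \cite[Proposition 3.3.2]{AP}.

After stratifying and compactifying a parameter space, the members of $\ku$ are
derived fibres of finitely many objects on such products $S\times\IP^n$. By the
last statement we may replace each of these objects by its zeroth cohomology
$B$. Let $d=\dim S$ and choose $m$ such that
$B_j:=\pr_*(B\otimes\ko_S(m-j))\in\ka$ for $0\le j\le d$. For any $s\in S$, the
skyscraper $\ko_s$ is a direct summand of the Koszul complex of $d$ general
hyperplanes through $s$. So the fibre of $B$ at $s$ is a summand of an iterated
extension of the objects $B_j[j]$. If $\Psi$ respects the $B_j$, it therefore
maps $\ku$ into $\kp(>\theta_1)$.

Apply the same argument to the derived duals of the members of $\ku$ and to the
dual stability condition, whose slicing is $\phi\mapsto\kp(-\phi)^\vee$. We
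obtain finitely many objects $B'_j\in\kp[\theta_2-1,\theta_2)$ such that each
member of $\ku$ is a summand of an iterated extension of the $B'_j[-j]$. If
$\Psi$ respects these too, it maps $\ku$ into $\kp(<\theta_2)$.
\end{proof}

\begin{theorem}\label{comparison}
Let $X\subset\IP^n$ be a closed subscheme, $z\in\IH$, $\phi\in\IR$, and $p$ a
nonzero polynomial. There is a passive P-datum of perfect complexes
$C_{-1},\dots,C_{-2n-2}$, with $N^j_i=0$ for $j\ne0$, such that for every
$A\in\Db(X)$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is $\sigma_z$-semistable of phase $\phi$ with Hilbert
polynomial $p$.
\item[(ii)] $A$ is P-stable for $(C_\bullet,N)$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $\Hom^j(\iota^*C,A)=\Hom^j(C,\iota_*A)$, we may assume $X=\IP^n$. Then
$p$ determines the class in the Grothendieck group. Let $\ku$ be the bounded
family of objects satisfying (i). If it is empty, take $C_i=0$ and $N^0_i=1$.
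Assume that it is not.

\medskip\noindent\emph{A gap in the phases.}
If $A\in\kp_z[\phi-\frac13,\phi+\frac13]$ has Hilbert polynomial $p$, its HN
factors $T$ satisfy $|Z(T)|\le2|Z(A)|$. By the support property, only finitely
many classes and hence finitely many phases occur for such $T$. So there is
$0<\eta<\frac19$ such that every object of $\kp_z[\phi-3\eta,\phi+3\eta]$ with
Hilbert polynomial $p$ belongs to $\ku$.

\medskip\noindent\emph{The datum.}
Choose Gaussian numbers $\theta_1\in(\phi-2\eta,\phi-\eta)$ and
$\theta_2\in(\phi+\eta,\phi+2\eta)$. By continuity there are distinct
$z_0,\dots,z_n\in\IH\cap\IQ(i)$ whose slicings have distance less than $\eta$
from $\kp_z$. Then $\ku\subset\kp_{z_k}(\theta_1,\theta_2)$. Lemma \ref{finite}
and Theorem \ref{reduction}, applied to $z_k$, give a functor $\Psi_k$ with
$\Psi_k(\ku)\subset\kp(\theta_1,\theta_2)$. Let $F_k$ and $F'_k$ be stable on
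$J$ of phases $\theta_1$ and $\theta_2-1$ for the parameter $z_k$. The datum
consists of the objects
\[ C(\Psi_k,F_k),\quad C(\Psi_k,F'_k)\qquad(k=0,\dots,n). \]
Put $N_i^0=\chi(C_i,A)$ for $A\in\ku$, and $N^j_i=0$ for $j\neq0$. By
\eqref{curve}, every member of $\ku$ is P-stable. Conversely, let $A$ be
P-stable.

\medskip\noindent\emph{The Hilbert polynomial.}
The numbers $\chi(C_i,A)$ fix $\ell_{\theta_1}(A)$ and $\ell_{\theta_2}(A)$ for
each $z_k$, so they fix $Z_{z_k}(A)$. If $h$ is the hyperplane class, then
$g^*h\equiv2H$, and hence
\[ Z_w(A)=\deg(g)\int_{\IP^n}e^{-wh/2}\ch(A). \]
This is a polynomial in $w$ of degree at most $n$ whose coefficients determine
$\ch(A)$. Its values at $n+1$ points agree with those for $\ku$. So $A$ has
Hilbert polynomial $p$.

\medskip\noindent\emph{Semistability.}
By \eqref{detect}, the phases of $A$ for $z_0$ lie in
\[ \bigl([\theta_1,\theta_1+1]\cup(\theta_1+\IZ)\bigr)\cap
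   \bigl([\theta_2-1,\theta_2]\cup(\theta_2+\IZ)\bigr)=[\theta_1,\theta_2]. \]
Thus $A\in\kp_z[\phi-3\eta,\phi+3\eta]$, and so $A\in\ku$.
\end{proof}

\begin{remark}
Let $z\in\IQ(i)$ and $A\in\ku$. By Lemma \ref{finite}, the object $C$
orthogonal to $A$ in Theorem \ref{faltings} can be chosen so that
$\Hom^j(C,B)=0$ for all $B\in\ku$ and $j\ne0,1$. The determinant of
$\mathrm{RHom}(C,-)$ then defines a $\Theta$-divisor on the moduli stack which
does not contain $A$.
\end{remark}

\section{Example: a semistable object without orthogonal}\label{example}

One would like to have Theorem \ref{faltings} for every stability condition in
the distinguished component of \cite{LLL}, which is the component containing
the $\sigma_z$. Anghel's surfaces without Ulrich sheaves \cite{An} rule this
out.

\begin{proposition}
There are a smooth projective surface $S$, a stability condition in its
distinguished component with central charge in $\IQ(i)$, and a semistable
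object $A$ such that $\Hom^*(C,A)\neq0$ for every nonzero $C\in\Db(S)$.
\end{proposition}

\begin{proof}
By \cite{An} there is a surface $S$ with a very ample divisor $H$ admitting no
Ulrich sheaf. That is, for a finite linear projection $\pi:S\to\IP^2$, no
nonzero sheaf on $S$ has trivial direct image. Take the usual tilted stability
condition with central charge $-\int e^{-wH}\ch$, where $w=(-3+i)/2$. It lies
in the distinguished component \cite[\S1.3]{LLL}. The objects $\ko_S(-H)$ and
$\ko_S(-2H)[1]$ lie in its heart and are stable
\cite[Corollary 3.11]{BMS}. Both have central charge $iH^2/4$, so their direct
sum $A$ is semistable.

If $\Hom^*(C,A)=0$, then the twists of $\pi_*(C^\vee)$ by $-1$ and $-2$ have no
cohomology. By Beilinson's theorem, $\pi_*(C^\vee)$ is a sum of shifts of
$\ko_{\IP^2}$. As $\pi$ is finite, each cohomology sheaf of $C^\vee$ has
trivial direct image and so vanishes. Hence $C=0$.
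\end{proof}

\section{Stability on products}\label{products}

From now on $z\in\IH\cap\IQ(i)$. On a product of elliptic curves, all stability
conditions are taken with respect to $\Lambda$. The uniqueness in (S1) has two
consequences. First, every stability condition is invariant under translations,
twists by $\Pic^0$, and inversion of a factor. Second, if its central charge is
a complex multiple of that of $\sigma_z$, then its slicing is that of
$\sigma_z$ with all phases moved by one constant. On a single curve, $\sigma_z$
is slope stability, and vector bundles have phases in $(-1,0)$.

\begin{lemma}\label{box}
Let $Y=E_1\times Y'$ be a product of elliptic curves and $D=\{x\}\times Y'$.
\begin{itemize}
\item[(a)] For any stability condition and $A\in\kp(\phi)$, we have
$\ko_D\otimes A\in\kp[\phi,\phi+1]$ and $A(-D)\in\kp(\le\phi)$.
\item[(b)] Let $F$ be a skyscraper $\ko_x$ or a line bundle on $E_1$, of phase
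$\alpha$. Then $F\boxtimes\kp(\phi)\subset\kp(\phi+\alpha)$ for $\sigma_z$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We follow \cite[\S2]{Li}. The object $\ko_D\otimes A$ is invariant under
$\Pic^0(E_1)$, and hence so is each of its HN factors $T$. Therefore $T$ is
supported on finitely many fibres over $E_1$. Otherwise a cohomology sheaf of
$T$, twisted by an ample bundle from $Y'$, would have an invariant direct image
of positive rank on $E_1$, which its determinant forbids. Thus $T(D)\cong T$.
By the triangle $A\to\ko_D\otimes A\to A(-D)[1]$, the first HN factor has a
nonzero map to $A$ or $A[1]$, and the last one receives a nonzero map from $A$
or $A[1]$. This is the first claim, and the same triangle gives the second.

(b) By (a) and (S2), every stability condition on $Y$ induces one on $Y'$ along
$\ko_x\boxtimes-$. Some autoequivalence of $\Db(E_1)$ takes $\ko_x$ to $F$, so
the same holds for $F\boxtimes-$. The one induced by $\sigma_z$ has central
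charge $Z(F)\cdot Z$. Hence $F\boxtimes-$ preserves semistability and moves
phases by a constant, namely the phase of $F\boxtimes\ko_y$. For $F=\ko_x$ this
is $0$. Applying this case to each factor of $Y'$ shows that $F\boxtimes\ko_y$
has phase $\alpha$ in general.
\end{proof}

Let $f:E^m\times J\to Y_m=(\IP^1)^m\times J$ be the quotient by the inversions
of the first $m$ factors. The fibre product $E\times_{\IP^1}E$ is the union of
the diagonal and the antidiagonal. So $f^*f_*A$ is an iterated extension of
objects $(\tau^*A)(-R)$, where $\tau$ is a product of inversions and $R$ is a
sum of fibres. By Lemma \ref{box}(a) and (S2), $\sigma_z$ induces a stability
condition on $Y_m$.

The pullback of $\ko_{\IP^1}(j)$ to $E$ has central charge $2j-z$. Its phase
$\alpha_j\in(-1,0)$ increases strictly with $j$. We normalise the stability
condition on $Y_m$ by multiplying the central charge by $(-2-z)^{n-m}$ and
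adding $(n-m)\alpha_{-1}$ to all phases. Put $\eps_j=\alpha_j-\alpha_{-1}$ and
$\eps=\eps_0\in(0,1)$. On $Y_m=\IP^1\times Y_{m-1}$, Lemma \ref{box}(b) now
reads
\begin{equation}\label{boxphase}
\ko(j)\boxtimes\kp(\phi)\subset\kp(\phi+\eps_j),\qquad
Z(\ko(j)\boxtimes B)=\frac{z-2j}{z+2}\,Z(B).
\end{equation}

The group $G=J\times\Pic^0(J)$ acts on $\Db(Y_m)$ through the last factor and
preserves the stability condition. The kernel $\kk_\gamma\in\Db(J\times J)$ of
$\gamma\in G$ is a line bundle of degree zero on the graph of a translation.
Next we construct a functor which raises all phases by $\eps$.

\begin{lemma}\label{rotation}
There are a kernel $\kk\in\Db(J\times J)$ and positive integers $a,b$ such that
$\Hom^j(\kk_\gamma,\kk)=0$ for all $\gamma\in G$ and $j\ne0$, and such that the
endofunctor $\Phi$ of $\Db(Y_m)$ defined by $\kk$ on the last factor satisfies
\[ \Phi\,\kp(\phi)\subset\kp(\phi+\eps),\qquad
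   Z\circ\Phi=\frac ab\cdot\frac z{z+2}\cdot Z. \]
\end{lemma}

\begin{proof}
Put $v=-|z|^2/2$, $u=v-z-\bar z$ and $\nu=z-v$. Then $u+\bar\nu=-z$ and
\[ \nu=\frac{|z+2|^2}{2}\cdot\frac z{z+2}, \]
so $\nu$ has argument $\pi\eps$. Rational points are dense in the unit circle,
so there is $w\in\IQ(i)$ with $|w|=|\nu|$ and
$\operatorname{Re}w>\operatorname{Re}\nu$. Choose an integer $k>0$ such that
$k^2u,k^2v\in\IZ$ and $k^2w\in\IZ[i]=\operatorname{End}(J)$. Let $o\in J$ be
the origin and $\kl_0=\ko(o\times J+J\times o-\Delta)$ the Poincar\'e bundle.
Define
\[ \kl=\bigl(\ko(k^2u\cdot o)\boxtimes\ko(k^2v\cdot o)\bigr)\otimes
   (1\times k^2w)^*\kl_0,\qquad \kk=([k]\times[k])_*\kl\,[1]. \]

The bundle $\kl$ has degree
$k^2(u+v+2\operatorname{Re}w)=2k^2\operatorname{Re}(w-\nu)>0$ on every
translate of the diagonal. The support of $\kk_\gamma$ is a divisor with
trivial normal bundle, and its preimage under $[k]\times[k]$ is a disjoint
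union of such translates. So $\Hom^j(\kk_\gamma,\kk)$ is a sum of groups $H^j$
of line bundles of positive degree on elliptic curves. It vanishes for $j\ne0$.

The functor $\Phi$ is the following composite, in this order: $[k]^*$, a twist
of degree $k^2u$, Mukai's transform, $(k^2w)^*$, a twist of degree $k^2v$,
$[k]_*$, and the shift. It acts on the rank and degree $(r,d)$ along $J$ by
\[ (r,d)\mapsto-k^4\bigl(d+ur,\ v(d+ur)-|w|^2r\bigr). \]
Thus it changes $d-zr$ into $k^4(\nu(d+ur)+|\nu|^2r)=k^4\nu(d-zr)$. So
$Z\circ\Phi=k^4\nu Z$, as required.

As $\Phi$ commutes with $f^*$, we may compute phases on $E^m\times J$. There
each of the functors above induces a stability condition from any given one.
This is clear for the autoequivalences. For an isogeny $\lambda$ it follows
from (S2), since $\lambda_*\ko$ is a sum of elements of $\Pic^0$ and
$\lambda^*\lambda_*$ is a sum of translations. The support property persists
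because all these functors act injectively on $\Lambda$. Hence $\Phi$ preserves
$\sigma_z$-semistability and moves phases by a constant congruent to $\eps$
modulo $2$. A point is mapped to $\ko_y\boxtimes F[1]$ with $F$ a vector bundle
on $J$. This object lies in $\kp(0,1)$ by Lemma \ref{box}(b), so the constant
is $\eps$.
\end{proof}

Each $s\in\Hom(\kk_\gamma,\kk)$ gives a natural transformation
$s:\gamma\to\Phi$. These transformations generate $\Phi$ in the following
sense.

\begin{lemma}\label{generate}
Let $U,Q\in\Db(Y_m)$ satisfy $\Hom^j(\gamma U,Q)=0$ for all $\gamma\in G$ and
$j<0$. Let $e:\Phi U\to Q$ be a morphism with $e\circ s_U=0$ for all torsion
elements $\gamma\in G$ and all $s\in\Hom(\kk_\gamma,\kk)$. Then $e=0$.
\end{lemma}

\begin{proof}
Applying a variable kernel to $U$ is a Fourier-Mukai functor
$\Db(J\times J)\to\Db(Y_m)$. Let $T$ be the image of $Q$ under its right
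adjoint. Then $\Hom^j(\kk_\gamma,T)=0$ for $j<0$, and $e$ corresponds to a
morphism $e':\kk\to T$ with $e'\circ s=0$ for all $s$ as above.

The shear $(x,y)\mapsto(x,y-x)$, followed by Mukai's transform in the first
factor and a shift, is an equivalence $\Db(J\times J)\to\Db(G)$ taking
$\kk_\gamma$ to $\ko_\gamma[-2]$. It identifies $\Hom^j(\kk_\gamma,-)$ with the
$j$-th cohomology of the derived fibre at $\gamma$. So $\kk$ becomes a vector
bundle $\mathcal V$, and $T$ becomes locally a complex of vector bundles
$T^0\to T^1\to\cdots$. The morphism $e'$ is then a map of sheaves from
$\mathcal V$ to $\ker(T^0\to T^1)\subset T^0$. The resulting map
$\mathcal V\to T^0$ vanishes at all torsion points. These are dense, so $e'=0$.
\end{proof}

\section{Removing a projective line}

\begin{proposition}\label{step}
Let $1\le m\le n$ and let $\ks$ be a finite set of semistable objects on $Y_m$.
There are a Fourier-Mukai functor $\Psi:\Db(Y_m)\to\Db(Y_{m-1})$ and $c>0$ with
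the properties (a), (b), (c) of Theorem \ref{reduction}.
\end{proposition}

\begin{proof}
Let $\pr:\IP^1\times Y_{m-1}\to Y_{m-1}$ be the projection and
$R_jA:=\pr_*(A\otimes\ko_{\IP^1}(-j))$. Each $t\in H^0(\ko_{\IP^1}(1))$ gives a
transformation $t:R_1\to R_0$. The resolution of the diagonal of $\IP^1$ yields
a triangle
\begin{equation}\label{beilinson}
\ko(-1)\boxtimes R_1A\longrightarrow\ko\boxtimes R_0A\longrightarrow A,
\end{equation}
whose first map is $t_0\boxtimes t_1-t_1\boxtimes t_0$ for a basis $t_0,t_1$.

\medskip\noindent\emph{The functors.}
For a finite subgroup $\Gamma\subset G$, let $V_\Gamma$ be the space of all
matrices
\[ \bigoplus_{\gamma\in\Gamma}(\gamma R_1)^{\oplus a}\longrightarrow
   \bigoplus_{\delta\in\Gamma}(\delta\Phi R_0)^{\oplus b} \]
whose entries are linear combinations of the composites
\[ \gamma R_1\xrightarrow{\ \gamma t\ }\gamma R_0\cong
   \delta\circ(\gamma-\delta)\circ R_0\xrightarrow{\ \delta s\ }\delta\Phi R_0,
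   \qquad s\in\Hom(\kk_{\gamma-\delta},\kk). \]
We regard these as morphisms of Fourier-Mukai kernels. An element
$f\in V_\Gamma\otimes\Mat_q(\IC)$ is a morphism between the $q$-fold sums, and
its cone defines a functor $\Psi_f$. We show that every $\Psi_f$ satisfies (a)
and (b), and then find one which satisfies (c). Property (a) holds with
$c=aq|\Gamma|$, by \eqref{boxphase}, \eqref{beilinson} and Lemma
\ref{rotation}.

\medskip\noindent\emph{Bounds for the phases.}
We have $\Hom(B,R_jA)=\Hom(\ko(j)\boxtimes B,A)$ and
$\Hom(R_jA,B)=\Hom(A,\ko(j-2)\boxtimes B[1])$. For $A\in\kp(\phi)$, it follows
from \eqref{boxphase} that $R_jA\in\kp[\phi-1-\eps_{j-2},\phi-\eps_j]$. Since
$\eps_{-2}<\eps_{-1}=0<\eps_1$, we get
\begin{equation}\label{bounds}
R_1A\in\kp[\phi-1,\phi),\quad R_0A\in\kp(\phi-1,\phi-\eps],\quad
\Phi R_0A\in\kp(\phi-1,\phi].
\end{equation}
In particular $\Psi_f\,\kp(\phi)\subset\kp(\phi-1,\phi+1)$ for all $\phi$.

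\medskip\noindent\emph{Property (b).}
Let $A$ and $\theta$ be arbitrary, and take cohomology for the heart
$\kp(\theta,\theta+1]$. Consider the truncation triangles $A'\to A\to A_-$ and
$A_+\to A'\to A_0$, where $A_-\in\kp(\le\theta)$, $A_+\in\kp(>\theta+1)$ and
$A_0=\kh^0A$. The last inclusion gives $\kh^{-1}\Psi_fA_-=0$ and
$\kh^1\Psi_fA_+=0$. So $\kh^0\Psi_fA'$ embeds into $\kh^0\Psi_fA$ and surjects
onto $\kh^0\Psi_fA_0$. Moreover, $\Psi_fA_0$ has cohomology only in degrees
$-1,0,1$. Therefore
\[ h_\theta(\Psi_fA)\ge h_\theta(\Psi_fA_0)\ge\ell_\theta(\Psi_fA_0)
   =c\,h_\theta(A). \]

\medskip\noindent\emph{Property (c) as an injectivity statement.}
Fix $A\in\ks$, of phase $\phi$. Put $\ka=\kp(\phi-1,\phi]$ and
$\ell=\ell_{\phi-1}$. As $\phi$ is Gaussian, $\ell$ has discrete image. So the
Serre quotient $\overline\ka=\ka/\kp(\phi)$ has finite length, and $\ell$ is
positive on its nonzero objects. Let $M\to R_1A$ be the truncation to phases
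greater than $\phi-1$, and let $M'=\Phi R_0A$. By \eqref{bounds} we have
$M\in\kp(\phi-1,\phi)$ and $M'\in\ka$. Put
\[ \mathbf M=\bigoplus_{\gamma\in\Gamma}(\gamma M)^{\oplus a},\qquad
   \mathbf M'=\bigoplus_{\delta\in\Gamma}(\delta M')^{\oplus b}. \]
Suppose that $f:\mathbf M^q\to\mathbf M'^q$ is injective in $\overline\ka$. Its
kernel in $\ka$ lies in $\kp(\phi)$, and so is zero because $\mathbf M$ has
smaller phases. Then $\Psi_fA$ is an extension of the cokernel and an object of
$\kp(\phi-1)[1]$, so it lies in $\ka$. Since $\ell(\Psi_fA)=c\,\ell(A)=0$, it
is semistable of phase $\phi$.

It thus suffices to find $\Gamma$ such that, for every $A\in\ks$,
\begin{equation}\label{hall}
\ell(V_\Gamma\mathbf U)\ge\ell(\mathbf U)\quad\text{for all subobjects }
\mathbf U\subset\mathbf M\text{ in }\overline\ka .
\end{equation}
Here $V_\Gamma\mathbf U$ is the sum of the images of $\mathbf U$ under the
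elements of $V_\Gamma$. Indeed, Lemma \ref{marriage}, applied in the product of
the categories $\overline\ka$ for $A\in\ks$, then gives one $f$ which is
injective for all $A\in\ks$.

\medskip\noindent\emph{The inequality for one subobject.}
For $U\subset M$ and $\gamma\in G$, let $T_\gamma U\subset M'$ be the sum of
the images of all composites
$\gamma U\to\gamma R_1A\xrightarrow{\gamma t}\gamma R_0A\xrightarrow{s}M'$.
Let $\Gamma_k\subset G$ be the subgroup of $k!$-torsion, and put
\[ W_k(U)=\sum_{\gamma\in\Gamma_k}T_\gamma U,\qquad
   d_k(U)=a\,\ell(U)-b\,\ell(W_k(U)). \]
We claim that for each $U\subset M$ in $\ka$ we have $d_k(U)\le0$ for $k\gg0$.

Take $k$ so large that $\ell(W_k(U))$ has reached its maximum. Let
$W\subset M'$ be the preimage of the largest subobject of phase $\phi$ in
$M'/W_k(U)$, and let $Q=M'/W$. Then $\ell(W)=\ell(W_k(U))$, and $W$ contains
$T_\gamma U$ for all torsion elements $\gamma$. By the naturality of $s$ and
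Lemma \ref{generate}, the composite
$\Phi U\xrightarrow{\Phi t}M'\to Q$ vanishes for every $t$.

Consider the heart $\ka'=\kp(\phi-1-\eps,\phi-\eps]$, which contains $R_0A$.
The maps $t:U\to R_0A$ factor through the zeroth $\ka'$-cohomology of $U$. Let
$W_0\subset R_0A$ be the sum of their images in $\ka'$. The functor $\Phi$ is
t-exact from $\ka'$ to $\ka$, so the vanishing just proved gives
$\Phi W_0\subset W$.

The first map of \eqref{beilinson} restricts to a map
$\ko(-1)\boxtimes U\to\ko\boxtimes W_0$; call its cone $A'$. Let $U''$ be the
cone of $U\to R_1A$. The $3\times3$ lemma gives triangles
\[ A'\to A\to A'',\qquad
   \ko(-1)\boxtimes U''\to\ko\boxtimes(R_0A/W_0)\to A''. \]
By \eqref{boxphase}, the first two terms of the second triangle lie in
$\kp(\le\phi)$, and hence so does $A''[-1]$. As $A$ is semistable of phase
$\phi$, the first triangle gives $A'\in\kp(\le\phi)$. On the other hand,
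$\ko\boxtimes W_0$ and $\ko(-1)\boxtimes U[1]$ lie in $\kp(>\phi-1)$. So
$A'\in\ka$, and
\[ 0\le a\,\ell(A')=b\,\ell(\Phi W_0)-a\,\ell(U)\le b\,\ell(W)-a\,\ell(U)
   =-d_k(U). \]

\medskip\noindent\emph{One group for all subobjects.}
We now work in $\overline\ka$. The functions $d_k$ decrease with $k$ and are
supermodular:
\[ d_k(U+U')+d_k(U\cap U')\ge d_k(U)+d_k(U'). \]
So there is a largest subobject $U_k$ at which $d_k$ attains its maximum. The
maxima are nonnegative and lie in a discrete set, so they are eventually
constant. From then on $U_{k+1}$ also maximises $d_k$, and hence
$U_{k+1}\subset U_k$. By finite length the $U_k$ stabilise. Applying the claim
to their limit shows that the maximum of $d_k$ is $0$ for $k\gg0$. Fix $k$
large enough for all $A\in\ks$, and let $\Gamma=\Gamma_k$.

Given $\mathbf U\subset\mathbf M$, let $U_\gamma\subset M$ be minimal with
$\mathbf U\subset\bigoplus(\gamma U_\gamma)^{\oplus a}$. The entries of a
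matrix in $V_\Gamma$ can be chosen independently, so
\[ \ell(\mathbf U)-\ell(V_\Gamma\mathbf U)\le
   a\sum_{\gamma\in\Gamma}\ell(U_\gamma)
  -b\sum_{\delta\in\Gamma}\ell\Bigl(\sum_{\gamma\in\Gamma}
     T_{\gamma-\delta}U_\gamma\Bigr). \]
The right side is a supermodular function of the tuple $(U_\gamma)$, invariant
under translation of the indices. Its largest maximiser is therefore a constant
tuple $U_\gamma=U$, at which its value is $|\Gamma|\,d_k(U)\le0$. This proves
\eqref{hall}.
\end{proof}

\section{Injectivity of general matrices}\label{injective}

For vector spaces, the following lemma is the characterisation of full
noncommutative rank by the absence of shrunk subspaces; see \cite{FR,IQS,SV}.
The divisibility step below adapts the regularity lemma of Ivanyos, Qiao and
Subrahmanyam \cite{IQS} to division algebras.

\begin{lemma}\label{marriage}
Let $M,M'$ be objects of a $\IC$-linear abelian category of finite length, and
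$\ell$ an additive function which is positive on nonzero objects. Let
$V\to\Hom(M,M')$ be a linear map such that $\ell(VU)\ge\ell(U)$ for all
$U\subset M$. Then for some $q\ge1$ there is $f\in V\otimes\Mat_q(\IC)$ such
that $f:M^q\to M'^q$ is injective.
\end{lemma}

\begin{proof}
Let $D$ be a division algebra over $\IC$. A matrix over the Euclidean ring
$D[t]$ can be diagonalised by invertible row and column operations, and a
nonzero element of $D[t]$ has finitely many zeros in $\IC$. Hence:
\begin{itemize}
\item[$(*)$] The rank of a matrix over $D[t]$, evaluated at $t\in\IC$, takes
its largest value for all but finitely many $t$.
\end{itemize}

\noindent\emph{Reduction to a division algebra.}
The map $f$ is injective if $\Hom(S,f)$ is injective for each of the finitely
many types $S$ of simple subobjects of $M$. It is enough to treat one $S$.
Indeed, solutions for the different $S$ can be repeated along the diagonal
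until they have the same size. By $(*)$, a general point of a polynomial curve
through them is then a common solution.

Put $D=\operatorname{End}(S)$. The $D$-subspaces of $\Hom(S,M)$ correspond to
the subobjects of $M$ which are powers of $S$, and likewise for $M'$. So we may
assume that $M$ and $M'$ are right $D$-vector spaces and that $\ell=\dim_D$. We
use induction on $r=\dim_DM$, the case $r=0$ being trivial. Let $\rho_q$ be the
largest rank of an element of $V\otimes\Mat_q(\IC)$.

\medskip\noindent\emph{The number $\rho_q$ is divisible by $q$.}
Let $\zeta$ be a primitive $q$-th root of unity. Choose invertible
$P,Q\in\Mat_q(\IC)$ with $QP=\zeta PQ$ such that the $P^iQ^j$ with $0\le i,j<q$
form a basis. Let $\sum v_{ij}\otimes P^iQ^j$ have rank $\rho_q$. Consider the
matrix $F=\sum v_{ij}x^iy^j$ over the ring $R$ obtained from $D$ by adjoining
variables $x,y$ which commute with $D$ and satisfy $yx=\zeta xy$. This ring is
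a noetherian domain, hence an Ore domain. So $F$ can be brought to echelon
form, say with $\rho$ pivots, by elementary row operations and by multiplying
rows on the left with nonzero elements of $R$.

Now substitute $x\mapsto tP$ and $y\mapsto t^eQ$. For $e\gg0$, each of the
finitely many pivots and multipliers becomes a matrix polynomial in $t$ whose
lowest coefficient is $dP^iQ^j$ with $0\ne d\in D$. Dividing by the lowest
power of $t$ and using $(*)$, we see that all of them are invertible for
general $t\in\IC$. So $\sum t^{i+ej}v_{ij}\otimes P^iQ^j$ has rank $\rho q$ for
general $t$. At $t=1$ it has the largest possible rank $\rho_q$. Thus
$\rho_q=\rho q$ by $(*)$.

\medskip\noindent\emph{Kernels of matrices of largest rank.}
If $f$ has rank $\rho_q$, then $f_1(\ker f)\subset\im f$ for every
$f_1\in V\otimes\Mat_q(\IC)$. To see this, choose bases in which
$f=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and
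$f_1=\left(\begin{smallmatrix}f_{11}&f_{12}\\f_{21}&f_{22}\end{smallmatrix}\right)$.
For $t\ne0$, the matrix $f+tf_1$ has the same rank as
\[ \begin{pmatrix}1+tf_{11}&tf_{12}\\ f_{21}&f_{22}\end{pmatrix}. \]
At $t=0$ the latter has rank $\rho_q+\rk f_{22}$. So $(*)$ forces $f_{22}=0$.

\medskip\noindent\emph{Conclusion.}
The integers $\rho_q/q\le r$ have a maximum. Call $f\in V\otimes\Mat_q(\IC)$
\emph{optimal} if $\rk(f)/q$ equals this maximum. Direct sums of optimal
elements are optimal. Let $U\subset M$ be spanned by the coordinates of all
kernel vectors of all optimal elements. Take optimal elements $f$ and $f'$,
with $f$ of size $q$. Apply the previous step to $f\oplus f'$ and to
$f_1=v\otimes e_{ij}$, where the matrix unit $e_{ij}$ maps a coordinate of $f'$
to a coordinate of $f$. Varying $f'$, $v$, $i$ and $j$ gives
$(VU)^q\subset\im f$.

If $U=M$, then $\rk f\ge q\dim(VM)\ge qr$, so $f$ is injective. If $U\ne M$,
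the induction hypothesis gives an element which is injective on a power of $U$.
After passing to a common size $q$, a general point of the line joining it to
an optimal element is optimal and injective on $U^q$, by $(*)$. Its kernel lies
in $U^q$ by the definition of $U$, and so is zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} D.~Abramovich, A.~Polishchuk: \emph{Sheaves of t-structures and
valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).
\bibitem{AH} J.~Alper, D.~Halpern-Leistner: \emph{The intrinsic approach to
moduli theory}, arXiv:2603.21412.
\bibitem{ACK} L.~\'Alvarez-C\'onsul, A.~King: \emph{A functorial construction
of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem{An} C.~Anghel: \emph{Smooth counterexamples to the
Eisenbud--Schreyer--Weyman Ulrich existence problem}, arXiv:2609.02718.
\bibitem{BMS} A.~Bayer, E.~Macr\`i, P.~Stellari: \emph{The space of stability
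conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent.
Math. 206 (2016).
\bibitem{Br} T.~Bridgeland: \emph{Stability conditions on triangulated
categories}, Ann. of Math. 166 (2007).
\bibitem{Fa} G.~Faltings: \emph{Stable $G$-bundles and projective connections},
J. Algebraic Geom. 2 (1993).
\bibitem{FR} M.~Fortin, C.~Reutenauer: \emph{Commutative/noncommutative rank of
linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin.
52 (2004).
\bibitem{FLZ} L.~Fu, C.~Li, X.~Zhao: \emph{Stability manifolds of varieties
with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{HP1} G.~Hein, D.~Ploog: \emph{Postnikov-stability for complexes},
arXiv:0704.2512.
\bibitem{HP2} G.~Hein, D.~Ploog: \emph{Postnikov-stability versus semistability
of sheaves}, arXiv:0901.1554.
\bibitem{IQS} G.~Ivanyos, Y.~Qiao, K.\,V.~Subrahmanyam: \emph{Non-commutative
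Edmonds' problem and matrix semi-invariants}, arXiv:1508.00690.
\bibitem{Li} C.~Li: \emph{A remark on stability conditions on smooth projective
varieties}, arXiv:2601.22994.
\bibitem{LLL} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari,
X.~Zhao: \emph{Stability conditions and moduli spaces on projective families},
arXiv:2607.28411.
\bibitem{LMP} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari, X.~Zhao:
\emph{Stability conditions on products of curves and Hilbert schemes of
surfaces}, arXiv:2512.14207.
\bibitem{Liu} Y.~Liu: \emph{Stability conditions on product varieties}, J.
Reine Angew. Math. 770 (2021).
\bibitem{MY} Y.~Mizuno, T.~Yoshida: \emph{Projectivity of Bridgeland moduli
spaces}, arXiv:2612.36353.
\bibitem{Po} A.~Polishchuk: \emph{Constant families of t-structures on derived
categories of coherent sheaves}, Mosc. Math. J. 7 (2007).
\bibitem{SV} A.~Schofield, M.~Van den Bergh: \emph{Semi-invariants of quivers
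for arbitrary dimension vectors}, Indag. Math. 12 (2001).
\bibitem{Ta} T.~Tajakka: \emph{Uhlenbeck compactification as a Bridgeland
moduli space}, Int. Math. Res. Not. (2023).
\end{thebibliography}

\end{document}
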